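# The least volume of a unit vector field on a round sphere: a proof of Pedersen's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $k\ge2$ the infimum of the volumes of smooth unit vector fields on $S^{2k+1}$ is $16^k\binom{4k}{2k}^{-1}\operatorname{vol}(S^{2k+1})$, and that it is not attained. This answers a question of Gluck and Ziller (1986) and proves a conjecture of Pedersen (1993). More generally, for every $n\ge5$ the Pontryagin cycles are the only mass minimizers in their mod 2 homology class in the unit tangent bundle of $S^n$.

## 1. Introduction

Let $V=T^1S^n$ be the unit tangent bundle of the unit sphere, with the Sasaki metric. The *volume* of a unit vector field $v$ is the volume of its graph in $V$:
$$\operatorname{Vol}(v)=\int_{S^n}\sqrt{\det\big(I+(\nabla v)^T\nabla v\big)}.$$
Gluck and Ziller [GZ] asked how small this can be on an odd-dimensional sphere.

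### Previous results

* On $S^3$ the minimizers are the Hopf fields [GZ]. On $S^5$ the Hopf fields are not even local minimizers (Johnson [J]).
* Pedersen [P] constructed a field with one singular point and very small volume. She conjectured that for odd $n\ge5$ its volume is the infimum over smooth fields, and that only the singular field attains it. The homological form of the conjecture says that the closure of its graph minimizes volume in its homology class; see [DGS].
* Brito, Chacón and Naveira [BCN] proved that $\operatorname{Vol}(v)\ge 4^k\binom{2k}{k}^{-1}\operatorname{vol}(S^{2k+1})$. To our knowledge this was the best explicit lower bound.
* Matuzas [M] recently showed that for $k\ge2$ the infimum is strictly larger than that bound, without an explicit gap.
* On $S^2$, Borrelli and Gil-Medrano [BG] proved that the analogue of Pedersen's field is minimizing.

The monograph [G] surveys the problem.

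The bounds of [GZ] and [BCN] come from the natural differential system $\theta,\alpha_0,\dots,\alpha_{n-1}$ on a tangent sphere bundle. Albuquerque [A] developed this system and asked which calibrations it produces. On $T^1S^{2k+1}$ the relevant calibration is $\theta\wedge\sum_j\binom kj\binom{2k}{2j}^{-1}\alpha_{2j}$; see [M].

No calibration can give a better bound. Indeed, the graphs of two opposite radial fields form a cycle in twice the class of a section, and its volume is exactly twice the bound of [BCN]. We therefore work modulo 2.

### New results

Regard a point $X=(x,v)\in V$ as an $(n+1)\times2$ matrix with orthonormal columns. For a unit vector $u$, let $R_u=I-2uu^T$. The *Pontryagin cycle* with vertex $E=(x_0,v_0)\in V$ is
$$P_E=\{R_uE:\ u\in S^n\}.$$
It consists of the fibre over $x_0$ together with the graph of Pedersen's field
$$v_E(x)=v_0-\frac{\langle v_0,x\rangle}{1-\langle x_0,x\rangle}\,(x-x_0),\qquad x\ne x_0 .$$
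This field is the parallel transport of $v_0$ along the geodesics issuing from $-x_0$.

By the Gysin sequence, the projection induces an isomorphism $H_n(V;\mathbb Z_2)\cong H_n(S^n;\mathbb Z_2)=\mathbb Z_2$. So $P_E$ and the graph of any smooth unit field both represent the nonzero class.

**Theorem A.** *Let $n\ge5$. Every rectifiable mod 2 cycle $T$ in the nonzero class of $H_n(V;\mathbb Z_2)$ has mass*
$$\mathbf M(T)\ \ge\ \frac{4^{\,n-1}}{\binom{2n-2}{n-1}}\operatorname{vol}(S^n).$$
*Equality holds if and only if $T=P_E$ for some $E\in V$.*

Reduction mod 2 does not increase mass. Hence the bound also holds for integral cycles homologous to a section.

**Theorem B (Pedersen's conjecture).** *For $k\ge2$, the infimum of $\operatorname{Vol}$ over smooth unit vector fields on $S^{2k+1}$ is*
$$\frac{16^k}{\binom{4k}{2k}}\operatorname{vol}(S^{2k+1}).$$
*It is not attained. The graphs of any minimizing sequence subconverge, as mod 2 flat chains, to a Pontryagin cycle.*

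The following table gives the first values, in units of $\operatorname{vol}(S^n)$.

| | bound of [BCN] | infimum | Hopf field |
|---|---|---|---|
| $S^5$ | $8/3$ | $128/35\approx3.657$ | $4$ |
| $S^7$ | $16/5$ | $1024/231\approx4.433$ | $8$ |

We also extend the theorem of [BG] to all dimensions $n\ge5$, even or odd.

**Corollary C.** *For $n\ge5$, the fields $v_E$ are exactly the volume minimizers among unit fields on $S^n$ that are smooth away from one point.*

We make no claim for $n=4$.

### Method

We move a cycle by all reflections $R_u$ with $u$ in a hyperplane. A nontrivial cycle sweeps out all of $V$, and $P_E$ does so exactly once. Averaging over hyperplanes reduces Theorem A to a sharp inequality for spaces of skew-symmetric matrices (Proposition 2). Sections 4 and 5 prove that inequality.

The use of integral geometry to prove mod 2 minimality goes back to Berger [Be] and was developed by Lê [Le]. A related Euclidean criterion of Liu [Li] was applied to determinantal cones in [CJZ].

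## 2. Reflections and the key inequality

Throughout, $m=n-1$ and $p=m-1$.

Identify $\Lambda^2\mathbb R^{m+2}$ with the skew-symmetric matrices by $(a\wedge b)u=\langle a,u\rangle b-\langle b,u\rangle a$. Give it the inner product $\frac12\operatorname{tr}(Y^TY')$, so that $\langle Y,a\wedge b\rangle=\langle Ya,b\rangle$. We write $|Y|$ for the associated norm and $\|\cdot\|$ for the Frobenius norm of a matrix.

For a subspace $L\subset\mathbb R^{m+2}$ of dimension $m$, put
$$\mathfrak m(L)=(\Lambda^2L)^\perp=\{Y:\ \langle Yl,l'\rangle=0\ \text{ for all } l,l'\in L\}.$$
For $X=(x,v)\in V$, let $L_X=\{x,v\}^\perp$. The Sasaki metric is $|\dot x|^2+|\dot v|^2-\langle\dot v,x\rangle^2$. Thus the map $Y\mapsto YX$ vanishes on $\Lambda^2L_X$ and is an isometry from $\mathfrak m(L_X)$ onto $T_XV$. We use it to identify these two spaces. The normal space of an $n$-plane in $T_XV$ is then an $m$-dimensional subspace of $\mathfrak m(L_X)$.

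For orthonormal vectors $f,g$, put
$$\nu(f,g)=\{f\wedge w:\ w\perp f,g\}.$$
This space has dimension $m$, and the common kernel of its elements is $\mathbb Rg$.

**Lemma 1.**

1. *$P_E=\{X\in V:\operatorname{rank}(X-E)\le1\}$. Each $X\in P_E\setminus\{E\}$ equals $R_uE$ for a unique $\pm u$.*
2. *Let $X,X'\in V$, and suppose that $X-X'$ has rank 2 and column space $\Pi$. Then $R_uX\in P_{X'}$ if and only if $u\in\Pi$. Moreover, no nonzero vector of $L_X^\perp$ is orthogonal to $\Pi$.*
3. *The normal space of $P_E$ at $X=R_uE\neq E$ is $\nu(f,u)$, where $f\in L_X^\perp$ is a unit vector orthogonal to $u$. Also,*
$$\mathcal H^n(P_E)=4^m\tbinom{2m}{m}^{-1}\operatorname{vol}(S^n).$$

*Proof.* (1) We have $R_uE-E=-2u(E^Tu)^T$. This gives one inclusion and the uniqueness. Conversely, suppose $X-E$ has rank one. Choose orthonormal $a,a'\in\mathbb R^2$ with $Xa=Ea$. The reflection exchanging $Ea'$ and $Xa'$ fixes $Ea$, so it sends $E$ to $X$.

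(2) If $R_uX=R_{u'}X'$, then $\Pi\subset\operatorname{span}(u,u')$, so $u\in\Pi$. Conversely, let $u=(X-X')a$. Since $|Xa|=|X'a|$, we have $R_uXa=X'a$, and (1) applies. The last assertion follows from $2\langle Xa,(X-X')a\rangle=|(X-X')a|^2$.

(3) The differential of $u\mapsto R_uE$ sends $w\perp u$ to $2(u\wedge w)X$. Put $r=|E^Tu|=|X^Tu|>0$. The component of $u\wedge w$ in $\Lambda^2L_X$ has squared norm $(1-r^2)|w'|^2$, where $w'$ is the projection of $w$ to $L_X\cap u^\perp$. So the Jacobian is $2^nr^{p}$.

An element $Y\in\mathfrak m(L_X)$ is normal exactly when $Yu=0$, and the elements of $\nu(f,u)$ have this property.

Finally, $r^2$ has the $\mathrm{Beta}(1,m/2)$ distribution on $S^n$. The mean of $r^p$ is therefore
$$\frac{\Gamma(\frac{m+1}2)\,\Gamma(\frac m2+1)}{\Gamma(m+\frac12)}=2^m\tbinom{2m}m^{-1}.$$
Integrating over $\mathbb{RP}^n$ gives the volume. ∎

Let $\nu\subset\Lambda^2\mathbb R^{m+2}$ be a subspace with orthonormal basis $Y_1,\dots,Y_m$. Define
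$$J_\nu(u)=|Y_1u\wedge\dots\wedge Y_mu|,\qquad F(\nu)=\mathbb E\,J_\nu(u),$$
where $\mathbb E$ is the expectation for a standard Gaussian vector $u\in\mathbb R^{m+2}$.

Given orthonormal $f,g$, write
$$u=xf+y+zg,\qquad y\perp f,g,\qquad \rho^2=x^2+|y|^2. \tag{1}$$
Then $J_{\nu(f,g)}(u)=\rho|x|^p$. Put $C_m=\mathbb E\big[\rho|x|^p\big]$.

**Proposition 2.** *Let $m\ge4$, and let $\nu\subset\mathfrak m(L)$ have dimension $m$. Then $F(\nu)\le C_m$. Equality holds if and only if $\nu=\nu(f,g)$ for some orthonormal $f,g$.*

In the equality case $f\in L^\perp$. Otherwise, orthogonality to $\Lambda^2L$ would force the hyperplane $g^\perp$ into the 3-dimensional space $L^\perp+\mathbb Rf$.

We shall often use the following fact. If a function on $\mathbb R^k$ is homogeneous of degree $d$, its Gaussian mean is $2^{d/2}\Gamma(\frac{k+d}2)/\Gamma(\frac k2)$ times its spherical mean. This gives
$$C_4=\frac{35}8,\qquad C_m=\Lambda_m\,\mathbb E\big[|u||x|^p\big],\qquad\text{where }\ \Lambda_m=\frac{\Gamma(m+\frac12)^2}{\Gamma(m)\Gamma(m+1)}. \tag{2}$$
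We have $\Lambda_{m+1}/\Lambda_m=1+\frac1{4m(m+1)}$ and $\Lambda_m\to1$. Hence $\log\Lambda_m\ge-\frac1{4m}$, and for $m\ge 4$,
$$\Lambda_m\ge\Lambda_4=1225\pi/4096>0.93956.$$
With $\vartheta=\frac{2m}{2m+1}$, it follows that
$$\Lambda_m^2/\vartheta\ge e^{-1/(8m^2)},\qquad\text{and}\qquad \Lambda_4^2/\vartheta>0.9931\ \text{ when } m=4. \tag{3}$$

## 3. Proof of the theorems from Proposition 2

### The inequality in Theorem A

Let $\Sigma$ be the rectifiable set carrying $T$, and let $\nu_X$ be its approximate normal space at $X$. For $\xi\in S^n$ define
$$\Psi_\xi:V\times\mathbb P(\xi^\perp)\to V,\qquad \Psi_\xi(X,[u])=R_uX.$$
Let $N_\xi^\Sigma(X')$ be the number of preimages of $X'$ in $\Sigma\times\mathbb P(\xi^\perp)$. This product has dimension $2n-1=\dim V$.

By Lemma 1(2), $N_\xi^{P_E}(X')=1$ whenever $X'-E$ has rank 2 and its column space is not contained in $\xi^\perp$. This holds for almost every $X'$. So $\Psi_\xi$ has mod 2 degree one on $P_E\times\mathbb P(\xi^\perp)$, and hence on the homologous cycle $T\times\mathbb P(\xi^\perp)$. Consequently
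$$N^\Sigma_\xi\ \ge\ 1=N_\xi^{P_E}\quad\text{almost everywhere}. \tag{4}$$

For $w\perp u,\xi$ we have $R_u\,d\Psi_\xi(\dot X,w)=\dot X-2(u\wedge w)X$. Let $Y_i$ and $w_j$ be orthonormal bases of $\nu_X$ and of $\{u,\xi\}^\perp$. The Jacobian of $\Psi_\xi$ on $\Sigma\times\mathbb P(\xi^\perp)$ is then
$$2^m\big|\det\langle Y_iu,w_j\rangle\big|=2^m\big|\det(u,\xi,Y_1u,\dots,Y_mu)\big|. \tag{5}$$
All the $Y_iu$ lie in $u^\perp$. So for fixed $u$, the mean of (5) over unit vectors $\xi\perp u$ is a dimensional constant times $J_{\nu_X}(u)$. The area formula and Fubini's theorem give
$$\int_{S^n}\int_VN_\xi^\Sigma(X')\,dX'\,d\xi=c(n)\int_\Sigma F(\nu_X)\,d\mathcal H^n(X),\qquad c(n)>0.$$
Apply this identity to $\Sigma$ and to $P_E$. By Lemma 1(3), inequality (4) and Proposition 2,
$$C_m\,\mathcal H^n(P_E)\ \le\ \int_\Sigma F(\nu_X)\,d\mathcal H^n\ \le\ C_m\,\mathcal H^n(\Sigma). \tag{6}$$

*Remark.* The first inequality in (6) also holds for $n=3$. There $C_2=\frac32$ and $F\le\frac12\mathbb E(|Y_1u|^2+|Y_2u|^2)=2$. This recovers the sharp bound $2\operatorname{vol}(S^3)$ of [GZ].

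### The equality case

Suppose equality holds throughout (6). Then $N_\xi^\Sigma(X')=1$ for almost every $(X',\xi)$.

After discarding a null set, each $X\in\Sigma$ is a density point of $\Sigma$ in some $n$-dimensional $C^1$ submanifold. We may also assume that the normal space there is $\nu(f_X,g_X)$, with $f_X\in L_X^\perp$. Put $E(X)=R_{g_X}X$.

**Claim.** *For all $X,X'\in\Sigma$, at least one of the following holds:*
$$X'\in P_X,\qquad X'\in P_{E(X)},\qquad X\in P_{E(X')}.$$

Suppose not. By Lemma 1, $X-X'$ has rank 2, and its column space $\Pi$ contains neither $g_X$ nor $g_{X'}$. Choose a unit vector $\xi\perp\Pi$ that is orthogonal to neither of them.

By Lemma 1(1) and (2), the relation $R_uX=R_{u'}X'$ defines a bijection $[u]\mapsto[u']$ of $\mathbb P(\Pi)$. Neither $f_X$ nor $f_{X'}$ is orthogonal to $\Pi$. So we can choose $u$ with $\langle u,f_X\rangle\ne0$ and $\langle u',f_{X'}\rangle\ne0$.

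Then $\nu_Xu=\{u,g_X\}^\perp$, which does not contain $\xi$. Hence (5) is nonzero at $(X,[u],\xi)$, and likewise at $(X',[u'],\xi)$.

Consider the map $(X,[u],\xi)\mapsto(R_uX,\xi)$ on the two $C^1$ submanifolds. It is a local diffeomorphism near each of these two points. The images of disjoint neighbourhoods, with first coordinate restricted to $\Sigma$, both have density one at $(R_uX,\xi)$. They therefore overlap in positive measure. This contradicts $N^\Sigma_\xi=1$ almost everywhere, and proves the Claim.

For any fixed $E_0$, the tangent planes of $\Sigma$ and $P_{E_0}$ agree almost everywhere on $\Sigma\cap P_{E_0}$. By Lemma 1(3), $E(X')=E_0$ for almost every $X'$ in this intersection.

The Claim and Fubini's theorem now show that almost every pair $(X,X')$ satisfies $E(X')=X$ or $E(X')=E(X)$. The first condition defines a null set of pairs. So $E(X)$ is almost everywhere equal to a constant $E$.

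Since $X=R_{g_X}E$, we have $\Sigma\subset P_E$ up to a null set. The two sets have equal measure, so $T=P_E$. ∎

### Proof of Theorem B

Use polar coordinates $\cos t\,x_0+\sin t\,y$ around $x_0$, and trivialize $TS^n$ by radial parallel transport. In this trivialization $v_E$ is the map $y\mapsto R_yv_0$, independently of $t$. In particular, $v_E$ does not extend continuously to $x_0$. By Theorem A, every smooth unit field has volume strictly greater than $\mathcal H^n(P_E)$.

The map $y\mapsto R_yv_0$ from $S^{n-1}$ to itself is even, so it has degree zero when $n$ is odd. Choose a smooth map $\psi:\mathbb R^n\to S^{n-1}$ with $\psi(ty)=R_yv_0$ for $t\ge1$. On the ball $t\le\varepsilon$, replace $v_E$ by $\psi(ty/\varepsilon)$.

The resulting field is smooth. On the ball, its covariant derivative is the sum of a bounded term and a term of size $O(\varepsilon^{-1})$ and rank at most $n-1$. The ball therefore contributes $O(\varepsilon^n\varepsilon^{1-n})$ to the volume. So the volumes tend to $\mathcal H^n(P_E)$ as $\varepsilon\to0$.

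The last assertion follows from Theorem A, the compactness theorem mod 2 [F, 4.2.26], lower semicontinuity of mass, and the fact that flat limits preserve homology classes. ∎

### Proof of Corollary C

We may assume the volume is finite. The graph is then a rectifiable current whose boundary is a flat $(n-1)$-cycle supported in one fibre. By the constancy theorem [F, 4.1.31], this boundary is an integer multiple of the fibre.

The Euler number of $S^n$ is even, so the fibre is nonzero in $H_{n-1}(V;\mathbb Z_2)$. The multiple is therefore even. Thus the graph is a mod 2 cycle of degree one over $S^n$, and Theorem A applies. ∎

## 4. Proposition 2 far from the equality cases

For a unit vector $f$, put
$$d(f)=\sum_{i=1}^m\big(1-|Y_if|^2\big).$$
In this section we show that **$F(\nu)<C_m$ if $d(f)\ge\frac1{13}$ for every $f$.**

### 4.1. Coordinates

Let $f_1,f_2$ be an orthonormal basis of $L^\perp$. We can choose the basis of $\nu$ in the form
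$$Y_1=s\,f_1\wedge f_2+c\,\widetilde Y_1,\qquad Y_i=\widetilde Y_i\ \ (i\ge2),\qquad \widetilde Y_i=f_1\wedge Ae_i+f_2\wedge Be_i .$$
Here $s^2+c^2=1$, and $A,B:\mathbb R^m\to L\cong\mathbb R^m$ satisfy $A^TA+B^TB=I$. Put
$$A_\phi=\cos\phi\,A+\sin\phi\,B,\qquad N=A_\phi^TA_\phi,\qquad\Delta=\det A_\phi,\qquad q=\frac1p\sum_{i\ge2}N_{ii},\qquad h=\sqrt q .$$
In this section primes denote $\phi$-derivatives. We have $A_\phi'^TA_\phi'=I-N$, so $0\le N\le I$. Let $\sigma_j$ be the $j$-th elementary symmetric function of the eigenvalues of $N$.

After rotating $f_1,f_2$, we may assume
$$q=\alpha\cos^2\phi+\beta\sin^2\phi,\qquad\alpha+\beta=1,\qquad0\le\beta\le\tfrac12 .$$
Put $\eta=c^2|Be_1|^2\in[0,c^2]$. Our hypothesis gives
$$p\beta+\eta=d(f_1)\ge\tfrac1{13}. \tag{7}$$

Write a unit vector as $u=r(\cos\phi\,f_1+\sin\phi\,f_2)+b$, with $r\ge0$ and $b\in L$. Let $D=\operatorname{diag}(c,1,\dots,1)$. The Gram matrix of the vectors $Y_iu$ is
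$$DA_\phi^T(r^2I+bb^T)A_\phi D+\zeta\zeta^T,\qquad\zeta=DA_\phi'^Tb-rs\,e_1 .$$
Since $(r^2I+bb^T)^{-1}=r^{-2}(I-bb^T)$, the matrix determinant lemma gives
$$J_\nu(u)^2=r^{2p-2}\big(c^2r^2\Delta^2+|w|^2-\langle b,w\rangle^2\big),\qquad w=cKb-rsk, \tag{8}$$
where $K=(\operatorname{cof}A_\phi)A_\phi'^T$ and $k=(\operatorname{cof}A_\phi)e_1$. Degenerate cases follow by continuity. Moreover,
$$\operatorname{tr}K=\Delta',\qquad\|K\|^2=\sigma_p-m\sigma_m,\qquad|k|^2=\det(N_{ij})_{i,j\ge2}\le q^p. \tag{9}$$

### 4.2. Reduction to scalar parameters

Let $\mu$ be the spherical mean of $r^p$. The spherical means of $r^{p-2}b_i^2$, of $r^pb_i^2$, and of $r^{p-2}b_i^2b_j^2$ with $i\neq j$ are, respectively,
$$\frac\mu p,\qquad\frac\mu{2m+1},\qquad\frac\mu{p(2m+1)}.$$
So by (8), the mean of $J_\nu^2r^{-p}$ for fixed $\phi$ is $\mu Q(\phi)$, where
$$Q=c^2\Big[\Delta^2+\frac{\|K\|^2}p-\frac{(\operatorname{tr}K)^2+2\|K_{\rm sym}\|^2}{p(2m+1)}\Big]+s^2\vartheta|k|^2 .$$
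Put $\gamma=\frac{m+2}{p(2m+1)}$. By (9) and the inequality $\|K_{\rm sym}\|^2\ge(\operatorname{tr}K)^2/m$,
$$Q\le c^2\Big[\frac{\sigma_p-\sigma_m}p-\frac\gamma m\Delta'^2\Big]+s^2\vartheta q^p. \tag{10}$$

Write
$$\operatorname{Av}\psi=\int_0^{2\pi}\psi\,d\phi\Big/\int_0^{2\pi}|\cos\phi|^p\,d\phi,$$
and put
$$M_c=\operatorname{Av}(h^{p-2}\cos^2\phi),\qquad M_s=\operatorname{Av}(h^{p-2}\sin^2\phi),\qquad M=\operatorname{Av}h^p=\alpha M_c+\beta M_s .$$
Assume for now that $\beta>0$. Apply the Cauchy–Schwarz inequality on the sphere with weight $r^ph^p$. With (2), this gives
$$\big(\Lambda_mF(\nu)/C_m\big)^2\le M\operatorname{Av}(Qh^{-p}). \tag{11}$$

We first remove $\Delta'$ by a Picone-type identity. Expand $\operatorname{Av}\big[h^{-p}(\Delta'-m\Delta h'/h)^2\big]\ge0$, integrate by parts, and use $h''+h=\alpha\beta h^{-3}$. The result is
$$\operatorname{Av}(h^{-p}\Delta'^2)\ \ge\ m\operatorname{Av}\big[h'\,(h^{-m}\Delta^2)'\big]=m\operatorname{Av}\big[h^{-p}(1-\alpha\beta h^{-4})\sigma_m\big].$$
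So, in estimating (11), we may replace the bracket in (10) by
$$\tfrac1p\big(\sigma_p-(1+p\gamma)\sigma_m\big)+\gamma\alpha\beta h^{-4}\sigma_m. \tag{12}$$

For fixed $h$, the expression (12) is a Schur-concave function of the eigenvalues $\lambda_i\in[0,1]$ of $N$. Indeed, it is symmetric and affine in each variable, and the coefficient of $\lambda_1\lambda_2$ is nonnegative. The last point holds because
$$\sigma_{m-3}(\lambda_3,\dots,\lambda_m)\ge(m-2)\lambda_3\cdots\lambda_m\qquad\text{and}\qquad1+p\gamma\le2\le m-2 .$$
The spectrum of $N$ majorizes its diagonal, which majorizes $(N_{11},q,\dots,q)$. Hence $h^{-p}$ times (12) is at most
$$\frac{h^p}p+N_{11}\Phi,\qquad\text{where }\ \Phi=h^{p-2}-\Big(\frac1p+\gamma\Big)h^p+\gamma\alpha\beta h^{p-4}.$$
The function $\Phi$ is even in $\phi$. The even part of $c^2N_{11}$ is $(c^2-\eta)\cos^2\phi+\eta\sin^2\phi$. We obtain
$$\frac{\Lambda_m^2}\vartheta\Big(\frac{F(\nu)}{C_m}\Big)^2\le\ \Xi:=M\big(s^2M+(c^2-\eta)I_c+\eta I_s\big), \tag{13}$$
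where
$$\vartheta I_c=M/p+\operatorname{Av}(\Phi\cos^2\phi),\qquad\vartheta I_s=M/p+\operatorname{Av}(\Phi\sin^2\phi).$$

The identity $\operatorname{Av}\big[(h^j\sin\phi\cos\phi)'\big]=0$, for $j=p$ and $j=p-2$, gives
$$(p+2)\operatorname{Av}(h^p\cos^2\phi)=M+p\alpha M_c,\qquad(p-2)\alpha\operatorname{Av}(h^{p-4}\cos^2\phi)=(p-1)M_c-M_s .$$
Substituting these, and arguing symmetrically for $I_s$, we find
$$I_c=\alpha M_c+\beta(a_mM_c+b_mM_s),\qquad I_s=\beta M_s+\alpha(a_mM_s+b_mM_c), \tag{14}$$
where
$$a_m=1+\frac1{2m}+\frac{(m+2)(m-2)}{2m(m-1)(m-3)},\qquad b_m=\frac1m-\frac{m+2}{2m(m-1)(m-3)}.$$
Pairs $(A,B)$ with $\beta>0$ are dense. By continuity, (13) also holds for $\beta=0$, with $I_c$ and $I_s$ given by (14).

It remains to show that $\Xi<\Lambda_m^2/\vartheta$.

### 4.3. The case $m\ge5$

Here $0\le b_m\le\frac15$ and $a_m+b_m\le\frac32$. The function $h^{p-2}$ is convex in $\beta\in[0,1]$, and $\operatorname{Av}(|\cos\phi|^{p-2}\sin^2\phi)=\frac1{p-1}\le\frac13$. Hence, for $\beta\le\frac12$,
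$$M_c\le1-\tfrac23\beta,\qquad M_s\le\tfrac13+\tfrac23\beta\le1-\tfrac23\beta,\qquad M\le1-\tfrac23\beta .$$
It follows that $I_c\le(1-\frac23\beta)(1+\frac12\beta)\le1$, and that
$$I_s\le\big(\tfrac13+\tfrac23\beta\big)\big(\tfrac32-\tfrac12\beta\big)+\tfrac15(1-\beta)\big(\tfrac23-\tfrac43\beta\big)=\frac{19+13\beta-2\beta^2}{30}\le\frac56 .$$
By (7) and (3),
$$\Xi\le\big(1-\tfrac23\beta\big)\big(1-\tfrac16\eta\big)\le e^{-\frac2{3p}(p\beta+\eta)}\le e^{-\frac2{39p}}<e^{-\frac1{8m^2}}\le\Lambda_m^2/\vartheta .$$

### 4.4. The case $m=4$

Now $a_4=\frac{13}8$ and $b_4=0$, so
$$I_c=\big(1+\tfrac58\beta\big)M_c,\qquad I_s=\big(\tfrac{13}8-\tfrac58\beta\big)M_s .$$
From $h\le(q+\cos^2\phi)/(2|\cos\phi|)$ we get $M_c\le1-\frac14\beta$. Hence $I_c\le1+\frac38\beta$.

Put $t=1-2\beta$, so that $q=\frac12(1+t\cos2\phi)$. By the binomial series, $M$ is a power series in $t^2$ with nonnegative coefficients. It equals $\frac{3\pi}{8\sqrt2}<\frac56$ at $t=0$, and $1$ at $t=1$. Therefore
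$$M\le1-\tfrac16(1-t^2)=1-\tfrac23\alpha\beta .$$
Similarly, $M_c-M_s=\operatorname{Av}(h\cos2\phi)$ is an odd power series in $t$ with nonnegative coefficients. Keeping two terms,
$$M_c-M_s\ge\frac{3\pi}{4\sqrt2}\Big(\frac t4+\frac{3t^3}{128}\Big)\ge0.416\,t+0.039\,t^3 .$$
Thus $M_s\le0.584+0.582\beta-0.039t^3$. Dropping the last term gives, for all $\beta\le\frac12$,
$$I_s\le0.949+0.581\beta-0.363\beta^2\le1+\tfrac38\beta .$$

*Suppose $\frac1{39}\le\beta\le\frac12$.* Then
$$\Xi\le\big(1-\tfrac23\alpha\beta\big)\big(1+\tfrac38\beta\big)=1-\tfrac7{24}\beta+\tfrac5{12}\beta^2+\tfrac14\beta^3<0.993 .$$
The last inequality holds at both endpoints, and the cubic is convex.

*Suppose $\beta\le\frac1{39}$.* Using $t^3\ge1-6\beta$, we get $M_s\le0.545+0.816\beta$. Hence
$$I_s\le0.886+0.986\beta\le1+\tfrac38\beta-0.098 .$$
By (7),
$$\Xi\le(1-0.649\beta)\big(1+\tfrac38\beta-0.098\eta\big)\le1-0.091(3\beta+\eta)\le0.993 .$$

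In both cases (3) gives $\Xi<\Lambda_4^2/\vartheta$, as required.

## 5. Proposition 2 near the equality cases

Now suppose that **$d(f_0)<\frac1{13}$ for some unit vector $f_0$.**

### 5.1. Coordinates

The Gram matrix of the vectors $Y_if_0$ has eigenvalues in $[0,1]$. Hence $J_\nu(f_0)^2\ge1-d(f_0)>\frac{12}{13}$.

Let $f$ maximize $J_\nu$ on the unit sphere. Then $W=\nu f$ is an $m$-dimensional subspace of $f^\perp$. Let $g$ be a unit vector orthogonal to $f$ and $W$.

For $w\in W$, let $Y_w\in\nu$ be the element with $Y_wf=w$. Then
$$Y_w=f\wedge w+Z_w,\qquad Z_w=g\wedge Sw+\Omega_w,\qquad S\in\operatorname{End}W,\quad\Omega_w\in\Lambda^2W .$$
For an orthonormal basis $w_i$ of $W$, put
$$\delta_0=\sum_i|\Omega_{w_i}|^2,\qquad\delta=\sum_i|Z_{w_i}|^2=\|S\|^2+\delta_0,\qquad\widetilde J(u)=|Y_{w_1}u\wedge\dots\wedge Y_{w_m}u| .$$
We have $J_\nu=J_\nu(f)\widetilde J$ and
$$J_\nu(f)^{-2}=\det\big(\delta_{ij}+\langle Z_{w_i},Z_{w_j}\rangle\big)\ge1+\delta.$$
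Therefore
$$\delta<\tfrac1{12},\qquad F(\nu)\le(1+\delta)^{-1/2}\,\mathbb E\widetilde J .$$
We shall prove that
$$\mathbb E\widetilde J\le(1+0.482\,\delta)\,C_m. \tag{15}$$
For $\delta\le\frac1{12}$ we have $\sqrt{1+\delta}\ge1+0.489\,\delta$. Also, $\delta=0$ means that $\nu=\nu(f,g)$. So (15) completes the proof of Proposition 2.

Because $f$ is a critical point of $\widetilde J$ on the sphere,
$$\sum_i\langle Z_{w_i}u,w_i\rangle=0\ \text{ for all }u.\qquad\text{In particular, }\ \sum_i\Omega_{w_i}w_i=0. \tag{16}$$

### 5.2. A pointwise bound

In the coordinates (1),
$$Y_wu=xw-\langle w,y\rangle f+Z_wu,\qquad Z_wu=zSw+\Omega_wy-\langle Sw,y\rangle g .$$
Put $e=y/|y|$ and
$$H=\sum_i|Z_{w_i}u|^2,\qquad U=|Z_eu|^2,\qquad\kappa=\langle Z_eu,e\rangle=z\langle Se,e\rangle .$$
These quantities do not depend on $x$. They satisfy $\kappa^2\le U\le H\le\delta(|u|^2-x^2)$. By (16) and Cauchy–Schwarz, also $\kappa^2\le p(H-U)$.

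Let $G$ be the $p\times p$ Gram matrix of the vectors $Y_wu$, where $w$ runs through an orthonormal basis of $W\cap e^\perp$. Using (16), we have
$$|Y_eu|^2=\rho^2+2x\kappa+U,\qquad\lambda:=\frac{\operatorname{tr}G}p=x^2-\frac{2x\kappa}p+\frac{H-U}p .$$
By Hadamard's inequality and the AM–GM inequality,
$$\widetilde J\le|Y_eu|\,\lambda^{p/2}-\mathcal D,\qquad\text{where }\ \mathcal D=|Y_eu|\big(\lambda^{p/2}-\sqrt{\det G}\big)\ge0 .$$

We average $|Y_eu|\lambda^{p/2}$ over the sign change $x\mapsto-x$. The two factors are oppositely ordered, so the mean of the product is at most the product of the means. The mean of $|Y_eu|$ is at most $\sqrt{\rho^2+U}$.

For the other factor we use Bonami's two-point inequality [Bo]:
$$\tfrac12\big(|a+b|^p+|a-b|^p\big)\le\big(a^2+(p-1)b^2\big)^{p/2}\qquad(a,b\in\mathbb R,\ p\ge2).$$
Take $b=\kappa/p$ and $a^2=x^2+(H-U)/p-b^2$. Then $a^2\ge x^2$, and the two values of $\lambda$ are $a^2+b^2\mp2xb$. By convexity, the mean of $\lambda^{p/2}$ is at most the left side above. It is therefore at most $(x^2+H_1/p)^{p/2}$, where
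$$H_1=H-U+\tfrac{p-2}p\kappa^2,\qquad0\le H_1\le H-\tfrac2pU .$$

Let
$$\mathcal R(x,t)=(x^2+t)^{p/2}-|x|^p-\tfrac p2\,t\,|x|^{p-2}.$$
This function is nonnegative, increasing and convex in $t\ge0$. We also have
$$\sqrt{\rho^2+U}\le\rho+\frac U{2\rho},\qquad\sqrt{\rho^2+U}\le\sqrt{1+\delta}\,|u|,\qquad UH_1\le\frac p8H^2 .$$
Expanding $\sqrt{\rho^2+U}\,(x^2+H_1/p)^{p/2}$ with these bounds gives
$$\mathbb E\widetilde J\le C_m+\mathbb ET_1+\mathbb ET_2+\mathbb ET_3-\mathbb E\mathcal D, \tag{17}$$
where
$$T_1=\tfrac12\rho|x|^{p-2}\Big(H-\frac{|y|^2}{\rho^2}U+\frac{p-2}p\kappa^2\Big),$$
$$T_2=\frac p{32}H^2|x|^{p-3},\qquad T_3=\sqrt{1+\delta}\,|u|\,\mathcal R(x,H/p).$$

### 5.3. The remainder terms

Put each $Z_{w_i}$ into the normal form of a skew-symmetric matrix. This shows that $H$ is $\delta$ times a convex combination of $\chi^2_2$-distributed variables, each independent of $x$.

In particular $\mathbb EH^2\le8\delta^2$, so $\mathbb ET_2\le\frac p4\delta^2\,\mathbb E|x|^{p-3}$. For $p=3$ this bound equals $\frac6{35}\delta^2C_4$. For $p\ge4$ it is at most $\frac18\delta^2C_m$, because
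$$C_m\ge\mathbb E|x|^{p+1}=p(p-2)\,\mathbb E|x|^{p-3}.$$
Since $\delta<\frac1{12}$, in all cases
$$\mathbb ET_2\le\tfrac1{70}\,\delta\,C_m. \tag{18}$$

For $T_3$, put $\varepsilon=\delta/p$ and $\ell_j=\int_0^1\big(t^2+\varepsilon(1-t^2)\big)^{j/2}dt$. Integration by parts gives $(j+1)\ell_j=1+j\varepsilon\ell_{j-2}$.

By Jensen's inequality, replacing $H/p$ by $\varepsilon\chi_2^2$ can only increase $\mathbb E\,\mathcal R(x,H/p)$. The resulting expectation is a Gaussian integral over $\mathbb R^3$, and a coordinate on $S^2$ is uniformly distributed. Hence
$$\frac{\mathbb E\,\mathcal R(x,H/p)}{\mathbb E|x|^p}\le(p+1)\ell_p-1-\frac{p\varepsilon}{p-1}=\frac{p-2}{p(p-1)}\,\delta^2\ell_{p-4}\le\frac{\delta^2}6\,\ell_{p-4}.$$
For $p\ge4$ we have $\delta\ell_{p-4}\le\frac1{12}$. For $p=3$, the quantity
$$\delta\ell_{-1}=\frac{3\varepsilon}{\sqrt{1-\varepsilon}}\log\frac{1+\sqrt{1-\varepsilon}}{\sqrt\varepsilon}$$
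increases with $\varepsilon$, as one sees from the defining integral. Since $\varepsilon\le\frac1{36}$, it is at most $\frac{\log12}{2\sqrt{35}}<0.211$.

By homogeneity and (2),
$$\mathbb ET_3\le\frac{\sqrt{13/12}}{\Lambda_4}\cdot\frac{0.211}6\,\delta\,C_m\le0.039\,\delta\,C_m. \tag{19}$$

### 5.4. The quadratic term

Let $\tau$ and $\omega$ be the means of $\langle Se,e\rangle^2$ and $|\Omega_ee|^2$ over unit vectors $e\in W$. For fixed $x$ and $|y|$, the means of $H$, $U$ and $\kappa^2$ are, respectively,
$$\|S\|^2+\frac{|y|^2}m\big(\|S\|^2+2\delta_0\big),\qquad\frac{\|S\|^2}m+|y|^2(\tau+\omega),\qquad\tau .$$
Let $\mathbb E'$ denote expectation for the Gaussian measure reweighted by $\rho|x|^{p-2}$ and normalized. Under it, $\rho^2$ has the $\chi^2_{2m-1}$ distribution. The ratio $|y|^2/\rho^2$ is independent of $\rho$ and has the $\mathrm{Beta}(\frac m2,\frac{m-2}2)$ distribution. Thus
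$$\mathbb E'x^2=\frac{(2m-1)(m-2)}{2m-2},\qquad\mathbb E'|y|^2=\frac{m(2m-1)}{2m-2},$$
$$\mathbb E'\frac{|y|^2}{\rho^2}=\frac m{2m-2},\qquad\mathbb E'\frac{|y|^4}{\rho^2}=\frac{(2m-1)(m+2)}{4(m-1)}>1 .$$
The total coefficient of $\tau$ in $\mathbb ET_1$ is therefore negative, and we drop that term. Since $C_m=\mathbb E[\rho|x|^{p-2}]\,\mathbb E'x^2$, we obtain
$$\frac{\mathbb ET_1}{C_m}\le\frac{2(m-1)}{(2m-1)(m-2)}\|S\|^2+\frac{\delta_0}{m-2}-\frac{m+2}{4(m-2)}\,\omega. \tag{20}$$

We claim that
$$\mathbb ET_1-\mathbb E\mathcal D\le\tfrac37\,\delta\,C_m. \tag{21}$$
Together with (17), (18) and (19), this gives (15), because $\frac37+\frac1{70}+0.039<0.482$.

For $m\ge5$, (21) follows at once from (20). For $m=4$, the right side of (20) is $\frac37\|S\|^2+\frac12\delta_0-\frac34\omega$. Since $\frac12-\frac74\cdot\frac1{24}<\frac37$, the following lemma gives (21) in this case too.

**Lemma 3.** *If $m=4$, then $\omega\ge\delta_0/24$ and $\mathbb E\mathcal D\ge C_4\,\omega$.*

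*Proof.* Put
$$\Omega_{ijk}=\langle\Omega_{w_i}w_j,w_k\rangle,\qquad \Theta=\sum_{i,j,k}\Omega_{ijk}\Omega_{jik}.$$
We have $\sum\Omega_{ijk}^2=2\delta_0$. The fourth moments on $S^3$ and (16) give
$$24\,\omega=2\delta_0+\Theta .$$
The tensor $\mathcal A_{ijk}=\Omega_{ijk}+\Omega_{jki}+\Omega_{kij}$ is alternating. Expanding its square gives
$$\Theta=\delta_0-\sum_{i<j<k}\mathcal A_{ijk}^2 .$$

We now use the hypothesis $\nu\subset\mathfrak m(L)$. First, $f\notin L$, since otherwise the 4-dimensional space $W=\nu f$ would lie in $L^\perp$. So $L\cap g^\perp$, which has dimension at least 3, projects injectively to $W$. Choose the basis so that $l_j=w_j+t_jf\in L$ for $j=2,3,4$ and suitable numbers $t_j$.

For distinct $i,j,k$ with $j,k\ge2$, we then have $\Omega_{ijk}=\langle Y_{w_i}l_j,l_k\rangle=0$. Therefore
$$\sum_{i<j<k}\mathcal A_{ijk}^2=\sum_{2\le j<k}(\Omega_{k1j}-\Omega_{j1k})^2\le2\delta_0 .$$
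So $\Theta\ge-\delta_0$, which proves the first assertion.

For the second, let $G^0=G-\lambda I$. The matrix $G$ is $3\times3$ and positive semidefinite, so Newton's inequality gives
$$\sqrt{\lambda\det G}\le\lambda^2-\tfrac16\|G^0\|^2 .$$
Also $|Y_eu|\ge|y|$, and
$$\lambda\le\big(|x|+\sqrt{H/3}\big)^2\le\big(1+\tfrac\delta3\big)|u|^2\le\tfrac{37}{36}|u|^2 .$$
Hence
$$\mathcal D\ge\frac{|y|}{\sqrt{37}\,|u|}\,\|G^0\|^2 .$$

Let $k_e(w,w')=\langle\Omega_we,w'\rangle$, and let $B_e$ be the symmetric part of the restriction of $k_e$ to $W\cap e^\perp$. By (16), $B_e$ is traceless.

The part of $G^0$ that is odd in $x$ and even in $z$ is $2x|y|B_e$. So the mean of $\|G^0\|^2$ over the signs of $x$ and $z$ is at least $4x^2|y|^2\|B_e\|^2$.

Since $k_e(\cdot,e)=0$, we have
$$\|B_e\|^2=\tfrac12\big(\|k_e\|^2+\operatorname{tr}(k_e^2)-|\Omega_ee|^2\big).$$
Its mean over $e$ is $\frac12\big(\frac14(2\delta_0+\Theta)-\omega\big)=\frac52\omega$.

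Finally, by homogeneity,
$$\mathbb E\big[x^2|y|^3/|u|\big]=\mathbb E|y|^3\cdot\frac{\mathbb E|u|^4}{\mathbb E|u|^5}=\frac{64}{21}.$$
Therefore
$$\mathbb E\mathcal D\ge\frac4{\sqrt{37}}\cdot\frac{64}{21}\cdot\frac52\,\omega\ge5\,\omega\ge C_4\,\omega .\qquad∎$$

This completes the proof of Proposition 2, and with it the proofs of Theorems A and B and Corollary C.

## References

[A] R. Albuquerque, *A fundamental differential system of Riemannian geometry*, arXiv preprint (2011); Rev. Mat. Iberoam. 35 (2019).

[Be] M. Berger, *Du côté de chez Pu*, Ann. Sci. École Norm. Sup. 5 (1972), 1–44.

[Bo] A. Bonami, *Étude des coefficients de Fourier des fonctions de $L^p(G)$*, Ann. Inst. Fourier 20 (1970), 335–402.

[BG] V. Borrelli and O. Gil-Medrano, *Area-minimizing vector fields on round 2-spheres*, J. Reine Angew. Math. 640 (2010), 85–99.

[BCN] F. Brito, P. M. Chacón and A. M. Naveira, *On the volume of unit vector fields on spaces of constant sectional curvature*, Comment. Math. Helv. 79 (2004), 300–316.

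[CJZ] H. Cui, X. Jiao and H. Zhu, *Real determinantal and Segre varieties: stability and area minimization*, arXiv:2611.23980.

[DGS] D. DeTurck, H. Gluck and P. Storm, *Lipschitz minimality of Hopf fibrations and Hopf vector fields*, arXiv:1009.5439.

[F] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[G] O. Gil-Medrano, *The Volume of Vector Fields on Riemannian Manifolds: Main Results and Open Problems*, Lecture Notes in Math. 2336, Springer, 2023.

[GZ] H. Gluck and W. Ziller, *On the volume of a unit vector field on the three-sphere*, Comment. Math. Helv. 61 (1986), 177–192.

[J] D. L. Johnson, *Volumes of flows*, Proc. Amer. Math. Soc. 104 (1988), 923–931.

[Le] H. V. Lê, *Application of integral geometry to minimal surfaces*, Internat. J. Math. 4 (1993); arXiv:1401.5227.

[Li] Z. Liu, *Area-minimizing submanifolds are not generically smooth, except for geodesics, minimal surfaces, and minimal hypersurfaces*, arXiv:2607.24735.

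[M] J. Matuzas, *A strict gap above the Brito–Chacón–Naveira bound for the Sasaki volume on higher odd spheres*, arXiv:2602.22961 (revised version).

[P] S. L. Pedersen, *Volumes of vector fields on spheres*, Trans. Amer. Math. Soc. 336 (1993), 69–78.
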